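\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\bP}{\mathbf P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\tP}{\widetilde{\mathbb P}}
\newcommand{\tE}{\widetilde{\mathbb E}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\gep}{\varepsilon}
\newcommand{\tf}{\textsc{f}}
\newcommand{\ind}{\mathbf 1}

\title[The intermediate phase of oriented percolation]{The intermediate phase of oriented percolation: existence in every dimension and sharp asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider oriented percolation on $\bbN\times\bbZ^d$ in which an edge with displacement $z$ is open with probability $pf(z)$, and let $Z_N$ count the open paths of length $N$ from the origin. For $d\ge5$ and sufficiently spread-out $f$, Lacoin found an interval $(p_c,p_c^{(2)})$ on which percolation occurs while $Z_N$ is exponentially smaller than its mean $p^N$. He conjectured that such an interval exists for all $d\ge3$. We prove this for every finitely supported $f$, including the nearest-neighbor model with $d=3$. We show that $p_c^{(2)}$ is also the point from which on $Z_N/p^N$ has a nonzero limit, and we characterize it by moments of order $1+2/d$. For the spread-out model with $d\ge3$ we find the leading order of both $p_c-1$ and $p_c^{(2)}-1$. Their ratio tends to $1/(d(2^{2/d}-1))$.
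\end{abstract}

\maketitle

\section{Introduction}

A supercritical oriented percolation cluster contains infinite paths, but it may contain far fewer long paths than a first moment computation suggests. Lacoin \cite{La} proved that this happens just above the percolation threshold for spread-out models of transversal dimension at least five. His proof compares a lower bound on the end of this intermediate phase with the lace expansion for $p_c$, so it needs both a small parameter and a high dimension.

We remove both restrictions. The idea is to show that the number of paths has a single transition, that at the transition point it is already comparable to its mean, and that this cannot happen at $p_c$. No numerical information on $p_c$ is needed. The same analysis gives the width of the intermediate phase to leading order in the spread-out limit. The proofs combine size biasing with ideas from the theory of directed polymers.

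\section{Model and results}

\subsection{The model}
Let $f$ be a finitely supported probability on $\bbZ^d$, $d\ge1$, whose support is not contained in an affine hyperplane. (Otherwise the model is trivial or reduces to a lower dimension.) Put $p_{\max}:=1/\max f$ and let $0<p<p_{\max}$. Under $\bbP=\bbP_p$, the edges $e=((n,x),(n+1,y))$ are open ($X_e=1$) independently with probability $pf(y-x)$. Let $\mathcal P$ be the event that an infinite open oriented path starts at $(0,0)$, and let $p_c:=\inf\{p:\bbP_p(\mathcal P)>0\}$.

Two examples are of special interest. The \emph{nearest-neighbor model} has $f(z)=\frac1{2d}\ind_{|z|_1=1}$. The \emph{spread-out model} has
\[
f(z)=f_L(z):=\frac{F(z/L)}{\sum_{y\in\bbZ^d}F(y/L)},
\]
where $F\ge0$ is even, bounded, compactly supported and almost everywhere continuous, with $\int F=1$.

\subsection{Growth rate and renormalized partition function}
Let $Z_N(x)$ be the number of open paths from $(0,0)$ to $(N,x)$, and set
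\[
Z_N:=\sum_xZ_N(x),\qquad W_N(x):=p^{-N}Z_N(x),\qquad W_N:=p^{-N}Z_N .
\]
Then $(W_N)$ is a martingale for the filtration $(\cF_N)$ generated by the edges up to time $N$. Call its limit $W_\infty$. On $\mathcal P$, the quantity $\limsup\frac1N\log Z_N$ is a.s.\ equal to a constant $\tf(p)\le\log p$ \cite{La}. We put $\tf(p)=-\infty$ if $\bbP_p(\mathcal P)=0$. As in \cite{La}, define
\[
p_c^{(2)}:=\inf\{p:\tf(p)=\log p\},\qquad p_c^{(3)}:=\inf\{p:\bbP_p(W_\infty>0)>0\},
\]
with $\inf\emptyset=p_{\max}$ for all three thresholds. Clearly $p_c\le p_c^{(2)}\le p_c^{(3)}$.

Let $b(n)$ be the probability that two independent random walks with step law $f$, started at the same site, first meet again at time $n$. We set
\[
\gep:=\sum_{n\ge2}b(n),\qquad p_{L^2}:=\frac1{1-\gep}.
\]

\subsection{Known results}
A second moment computation in the style of \cite{CD} gives $p_c^{(3)}\le p_{L^2}$. If $d\ge3$ and $f$ is uniform on its support, then $p_{L^2}<p_{\max}$. For the nearest-neighbor model with $d\le2$ one has $p_c^{(2)}=p_{\max}$; see \cite{La} and its references. Write $\Sigma_L:=\sum_{k\ge2}f_L^{*2k}(0)$, which is of order $L^{-d}$ when $d\ge3$. The main theorem of \cite{La} gives
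\begin{equation}\label{old}
p_c^{(2)}\ge1+(\log2+o(1))\Sigma_L\quad(L\to\infty),\qquad
p_c^{(2)}\ge1+\frac{\log2+o(1)}{2d^2}\quad(d\to\infty)
\end{equation}
for the spread-out and the nearest-neighbor model respectively. Van der Hofstad and Sakai \cite{HS} proved $p_c=1+(\frac12+o(1))\Sigma_L$ for $d>4$, which yields $p_c<p_c^{(2)}$ for $d>4$ and large $L$. They conjectured the same formula for $d=3,4$; its analogue for the contact process is in \cite{DP}. The nearest-neighbor $p_c$ has since been expanded for large $d$ in \cite{Ka}. The existence of the growth rate as a limit, and its relation to polymers at zero temperature, are studied in \cite{GGM,FJ}.

The closest later work concerns directed polymers. Junk and Lacoin \cite{JL1,JL2} proved that the polymer martingale either has a positive limit or decays exponentially. Together with results of Junk \cite{J1,J2}, this identifies $1+2/d$ as the integrability exponent at the critical temperature. Those papers assume strictly positive site weights, so they do not cover closed edges and involve no percolation threshold.

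\subsection{Results}
The first theorem proves the conjectures $p_c<p_c^{(2)}$ and $p_c^{(2)}=p_c^{(3)}$ of \cite{La}. It also decides what happens at this threshold.

\begin{theorem}\label{main}
For every $d\ge1$ and every $f$,
\[
p_c<p_c^{(2)}=p_c^{(3)}.
\]
For $p\in(0,p_{\max})$ the following are equivalent, and they hold if and only if $p\ge p_c^{(2)}$:
\begin{itemize}
\item[(i)] $\bbP_p(W_\infty>0)>0$;
\item[(ii)] $\tf(p)=\log p$;
\item[(iii)] $\bbE_p\sum_xW_N(x)^{1+2/d}\le1$ for every $N\ge1$.
\end{itemize}
Moreover, if $p_{L^2}<p_{\max}$, then $p_c^{(2)}<p_{L^2}$.
\end{theorem}

In particular, the nearest-neighbor model satisfies $p_c<p_c^{(2)}=p_c^{(3)}<p_{L^2}<p_{\max}$ for all $d\ge3$. The second theorem replaces \eqref{old} by exact asymptotics.

\begin{theorem}\label{asym}
For the spread-out model with $d\ge3$, as $L\to\infty$,
\[
p_c^{(2)}=1+\Big(\frac d2\big(2^{2/d}-1\big)+o(1)\Big)\Sigma_L,\qquad
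p_c=1+\Big(\frac12+o(1)\Big)\Sigma_L .
\]
For the nearest-neighbor model, as $d\to\infty$,
\[
p_c^{(2)}=1+\frac{\log2+o(1)}{2d^2}.
\]
\end{theorem}

With $\psi(\alpha):=(2^\alpha-1)/\alpha$, the coefficients of $\Sigma_L$ in $p_c$, $p_c^{(2)}$ and $p_{L^2}$ are $\psi(-1)$, $\psi(2/d)$ and $\psi(1)$. The constant in \eqref{old} is $\psi(0+)$. Thus the first bound in \eqref{old} is not sharp in any dimension, while the second one is sharp. The formula for $p_c$ is new only for $d=3,4$.

The equivalence in Theorem \ref{main} is the percolation counterpart of the polymer results above, and its proof follows the general plan of \cite{JL1}. The localization step of that plan is replaced here by a short stopped second moment computation (Proposition \ref{loc}). Other borrowed ideas are credited where they are used.

\subsection{Open questions}
We do not obtain an explicit lower bound on $p_c^{(2)}-p_c$ for a given $f$. Nor do we determine the order of the error terms in Theorem \ref{asym}.

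\section{Technical preliminaries}

\subsection{Notation and monotonicity}
All paths have their steps in the support of $f$. Let $\bP$ be the law of the random walk $T$ with step law $f$ started at $0$, and let $v$ be its mean step. For a path $S$, let $\bP(S)$ be the product of $f$ over its steps. Let $\theta_{n,x}$ be the shift of the environment by $(n,x)$. With $\Gamma:=|\mathrm{supp}f|/p>1$ we have
\begin{equation}\label{jump}
W_{n+1}\le\Gamma W_n,\qquad\max_xW_{n+1}(x)\le\Gamma\max_xW_n(x).
\end{equation}
For $\alpha>0$ put
\[
\Phi_N(\alpha):=\bbE\sum_xW_N(x)^{1+\alpha}.
\]
This is continuous in $\alpha$ and $p$. It is non-increasing in $p$. Indeed, for $p'<p$, keep each open edge with probability $p'/p$. The conditional mean of the new $W_N(x)$ is the old one, and Jensen's inequality applies.

\subsection{Pairs of paths}
For two paths of length $n$ put $w(S,S'):=p^{-2n}\bbP(S\text{ and }S'\text{ are open})$. This is at least $\bP(S)\bP(S')$, with equality if the paths share no edge. Define
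\[
k(1):=1/p,\qquad k(n):=b(n)\quad(n\ge2).
\]
The pairs of length $n$ started at the origin whose meeting times are exactly $0=t_0<\dots<t_r$ have total weight
\begin{equation}\label{ren}
\prod_{j=1}^rk(t_j-t_{j-1})\quad\text{if }t_r=n,\qquad\text{and at most this if }t_r<n.
\end{equation}
For a sequence $a$ write $R_a:=\sum_{r\ge0}a^{*r}$. Then $\Phi_n(1)=R_k(n)$. The total mass of $k$ is $1/p+\gep$, which equals $1$ at $p=p_{L^2}$.

Let $D$ be the law of the difference of two independent steps, and put $\chi:=1/p-D(0)>0$. Since $b(1)=D(0)$, we have $\sum_{n\ge0}D^{*n}(0)=1/(1-D(0)-\gep)\in(1,\infty]$. Therefore
\begin{equation}\label{green}
p<p_{L^2}\iff\chi\sum_{n\ge0}D^{*n}(0)>1.
\end{equation}
For $d\le2$ the series diverges, so $p_{L^2}\ge p_{\max}$.

\subsection{Conditional variances}
Put $I_n:=\sum_xW_n(x)^2$ and $Q_n(G):=\sum_{x,y}W_n(x)W_n(y)G(x-y)$. The variances of $X_e/p$, summed over the edges leaving one site, add up to $\chi$. By independence of the edges,
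\begin{equation}\label{quad}
\bbE[Q_{n+1}(G)\mid\cF_n]=Q_n(D*G)+\chi G(0)I_n .
\end{equation}
Taking $G\equiv1$ gives, for every stopping time $\tau$,
\begin{equation}\label{stop}
\bbE W_{n\wedge\tau}^2=1+\chi\,\bbE\sum_{j<n\wedge\tau}I_j .
\end{equation}

\section{Size biasing}

\subsection{The spine}
We use the construction of \cite{Bi,La}. Sample $T$ independently of $X$, and open all the edges of $T$, which is called the \emph{spine}. Let $\tP$ be the joint law of $T$ and the resulting environment. For every $g\ge0$ depending on times up to $n$,
\begin{equation}\label{spine}
\tE[g(X,T)]=p^{-n}\,\bbE\sum_{S\text{ open},\ |S|=n}g(X,S),
\end{equation}
where the paths start at the origin. In particular $\tP(A)=\bbE[W_n\ind_A]$ for $A\in\cF_n$. Put $\bar Z_n:=Z_n(T_n)\ge1$ and $\bar W_n:=p^{-n}\bar Z_n$. Then \eqref{spine} gives
\begin{equation}\label{ident}
\Phi_n(\alpha)=\tE\bar W_n^\alpha,\qquad\bbP(Z_n(y)>0)=p^n\,\tE[\ind_{T_n=y}/\bar Z_n].
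\end{equation}
Under $\tP$, the spine increments and the environments seen from the spine are independent over disjoint time intervals. Their law depends only on the length of the interval. Hence $\Phi_{n+m}(\alpha)\ge\Phi_n(\alpha)\Phi_m(\alpha)$.

Given $\ell\ge1$, let $U_{i,j}$ be $p^{-(j-i)\ell}$ times the number of open paths from $(i\ell,T_{i\ell})$ to $(j\ell,T_{j\ell})$ that are off the spine at all intermediate multiples of $\ell$. Then
\begin{equation}\label{dec}
\bar W_{m\ell}=\sum_{0=i_0<\dots<i_r=m}\ \prod_{s=1}^rU_{i_{s-1},i_s},
\end{equation}
and the factors in each product are independent. By \eqref{spine}, $\tE U_{0,j}$ is the total $w$-weight of the pairs from the origin that meet at time $j\ell$ but not at $\ell,\dots,(j-1)\ell$.

\subsection{A criterion for a nonzero limit}

\begin{lemma}\label{ui}
If $\sum_m\bar W_{m\ell}<\infty$ $\tP$-a.s.\ for some $\ell$, then $\bbE W_\infty=1$.
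\end{lemma}

\begin{proof}
Since $\bar Z_t$ is non-decreasing in $t$, we have $\sum_t\bar W_t<\infty$ a.s. Splitting paths at their last visit to the spine gives $W_n=\sum_{t\le n}\bar W_tV_{t,n}$, where $\tE[V_{t,n}\mid T,\cF_t]\le1$. Keep only the terms with $\sum_{s\le t}\bar W_s\le A$. Their sum has mean at most $A$, so
\[
\bbE[W_n\ind_{W_n>A^2}]=\tP(W_n>A^2)\le\tP\Big(\sum_t\bar W_t>A\Big)+\frac1A .
\]
Thus $(W_n)$ is uniformly integrable.
\end{proof}

\subsection{A finite volume criterion}
The criterion of \cite{La} is $\tE\log\bar W_N>0$. It is the limit $\alpha\to0$ of the following one. We test for favorable regions as in \cite{JL1}, restrict the test to a diffusive tube, and conclude with the fractional moment bound of \cite{CV}.

\begin{proposition}\label{crit}
If $\Phi_N(2/d)>1$ for some $N$, then $\tf(p)<\log p$.
\end{proposition}

\begin{proof}
Fix $\alpha\in(0,2/d)$ with $\lambda:=\Phi_N(\alpha)>1$. Let $s=jN$ with $j$ large. Then $\tE\bar W_s^\alpha\ge\lambda^j$ and $\bar W_s\le\Gamma^s$. A dyadic decomposition yields $u\ge1$ with $u^\alpha\tP(\bar W_s\ge u)\ge\lambda^{j/2}$. In particular $u\to\infty$ as $j\to\infty$, and $s\le C\log u$. The event $A:=\{W_s\ge u\}$ satisfies
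\[
q:=\tP(A)\ge u^{-\alpha},\qquad\bbP(A)\le q/u .
\]

Fix $\delta>0$ with $(2d+3)\delta<1-d\alpha/2$. Set $m:=\lceil u^\delta/q\rceil$ and $n:=ms$, so that $n\le u^{\alpha+2\delta}$ for large $j$. Let $\mathcal N$ be the number of $i\in\{0,\dots,m-1\}$ for which $\theta_{is,x}X\in A$ for some $x$ with $|x-isv|_\infty\le u^\delta\sqrt n$. Under $\bbP$, this is a sum of independent indicators, and for large $j$
\[
\bbE\mathcal N\le m(3u^\delta\sqrt n)^d\,q/u\le2\cdot3^du^{(2d+1)\delta+d\alpha/2-1}\le u^{-\delta}.
\]
Hence $\bbP(\mathcal N\ge J)\le u^{-J\delta}$. We fix an integer $J>2d(\alpha+2\delta)/\delta$.

Under $\tP$, the $m$ events $\{\theta_{is,T_{is}}X\in A\}$ are independent and have probability $q$, and $mq\ge u^\delta$. By Hoeffding's inequality, $|T_{is}-isv|_\infty\le u^\delta\sqrt n$ for all $i<m$, except with probability at most $2dm\,e^{-cu^{2\delta}}$. Together with Chernoff's bound, this gives $\tP(\mathcal N<J)\le e^{-cu^\delta}$ for large $j$. By Cauchy--Schwarz,
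\[
\bbE\sqrt{W_n}\le\bbP(\mathcal N\ge J)^{1/2}+\tP(\mathcal N<J)^{1/2}\le2u^{-J\delta/2}.
\]
At most $Cn^d$ sites can be reached at time $n$. So for large $j$ we have $\gamma:=\sum_x\bbE\sqrt{W_n(x)}<1$.

Decompose paths according to their positions at multiples of $n$. Subadditivity of the square root gives $\bbE\sqrt{W_{in}}\le\gamma^i$. By Borel--Cantelli, $W_{in}\le\gamma^i$ for all large $i$, almost surely. With \eqref{jump} this yields $\tf(p)\le\log p+n^{-1}\log\gamma$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Below the second moment threshold}
Quadratic forms built on the Green function were used for localization in \cite{CH,JL1}. We apply one to the unnormalized weights, stopped when one of them becomes large.

\begin{proposition}\label{loc}
If $p<p_{L^2}$ and (iii) holds, then $\bbE W_\infty=1$.
\end{proposition}

\begin{proof}
Let $u\ge1$, $\tau:=\inf\{n:\max_xW_n(x)>u\}$ and $\alpha:=2/d$. We first bound $\bbP(\tau<\infty)$ by the restart argument of \cite{JL1}. Put $q:=\bbP(\tau\le m)$. On $\{\tau\le m\}$, restart from a site where $W_\tau(x)>u$, and repeat. By the Markov property, with probability at least $q^j$ we have $W_n(x)\ge u^j$ for some $x$ and some $n\le jm$. Hence
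\[
q^ju^{j(1+\alpha)}\le\sum_{n\le jm}\Phi_n(\alpha)\le jm+1 .
\]
Letting $j\to\infty$ and then $m\to\infty$ gives $\bbP(\tau<\infty)\le u^{-1-\alpha}$.

By \eqref{green} we can fix $K$ such that $G:=\sum_{j<K}D^{*j}$ satisfies $c:=\chi G(0)-1>0$. As $D*G\ge G-\ind_{\{0\}}$, identity \eqref{quad} gives
\[
\bbE[Q_{n+1}(G)\mid\cF_n]\ge Q_n(G)+cI_n .
\]
Since $\sum_xG(x)=K$, \eqref{jump} gives $Q_{n\wedge\tau}(G)\le K\Gamma u\,W_{n\wedge\tau}$. Therefore
\[
c\,\bbE\sum_{j<n\wedge\tau}I_j\le\bbE Q_{n\wedge\tau}(G)\le K\Gamma u .
\]
By \eqref{stop}, $\bbE W_{n\wedge\tau}^2\le Cu$, with $C$ independent of $n$ and $u$. The stopped martingale thus converges in $L^2$, and
\[
1=\bbE[W_\infty\ind_{\tau=\infty}]+\bbE[W_\tau\ind_{\tau<\infty}]\le\bbE W_\infty+\sqrt{Cu\cdot u^{-1-\alpha}}.
\]
Let $u\to\infty$.
\end{proof}

\subsection{Near and above the second moment threshold}
Here $d\ge3$. Let $\mathcal R$ be the class of nonnegative sequences $a$ such that $n^{d/2}a(n)$ has a positive finite limit. We use three published results.

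\begin{itemize}
\item[(a)] $b\in\mathcal R$. This is the first return asymptotics of \cite{DK}, applied to the transient aperiodic walk with step law $D$ on the lattice it generates.
\item[(b)] $\mathcal R$ is stable under convolution. If $a\in\mathcal R$, $a(0)=0$ and $\sum a<1$, then $R_a\in\mathcal R$ \cite[Appendix A]{Gi}.
\item[(c)] Let $K\in\mathcal R$ be a strictly positive probability on $\{1,2,\dots\}$, and let $(\omega_i)_{i\ge0}$ be i.i.d.\ uniform signs. There is $h>0$ such that almost surely
\[
\sum_{r\ge0}\ \sum_{0=s_0<\dots<s_r}\ \prod_{j=1}^re^hK(s_j-s_{j-1})\Big(1+\frac{\omega_{s_j-1}}2\Big)<\infty .
\]
\end{itemize}

In (c), $1+\omega/2=e^{\beta\omega}/\cosh\beta$ with $\tanh\beta=1/2$. The sum is therefore that of the partition functions of a disordered pinning model with exponent $d/2-1\ge1/2$. Its critical point $h_c(\beta)$ is positive by \cite[Theorem 2.2]{BL}, and the sum is finite for $h<h_c(\beta)$ by \cite[Theorem 2.1]{Mo}.

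The reduction of such problems to pinning goes back to \cite{Bi,BS}. A rank-one subtraction similar to the one below is used for superprocesses in \cite{HXX}.

\begin{proposition}\label{pin}
If $\bar p:=p_{L^2}<p_{\max}$, there is $p_0<\bar p$ such that $\bbE_pW_\infty=1$ for all $p\in[p_0,p_{\max})$.
\end{proposition}

\begin{proof}
For $p>\bar p$ we have $\sum_n\tE\bar W_n=\sum_nR_k(n)<\infty$, and Lemma \ref{ui} applies. So let $p\le\bar p$, and use \eqref{dec} with $\ell=2$.

\smallskip\noindent\emph{Step 1: the kernels.}
Put $\bar k_p(n):=\tE U_{0,n}$. With $k_0(i):=k(2i)$, $k_0(0):=0$ and $k_1(i):=k(2i+1)$, formula \eqref{ren} gives
\[
\bar k_p(n)=k_0(n)+(k_1*R_{k_0}*k_1)(n-1).
\]
By (a) and (b), $\bar k_p\in\mathcal R$. Its total mass is continuous in $p$ and equals $1$ at $\bar p$. Fix $z_1\ne z_2$ in the support of $f$ and set
\[
\kappa:=f(z_1)^2f(z_2)^2(1-\bar pf(z_1))(1-\bar pf(z_2))\in(0,b(2)).
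\]
Note that $\bar k_p(1)=p^{-2}+b(2)$. Define
\[
K_p(n):=\kappa\,R_{\bar k_p-\kappa\ind_{\{1\}}}(n-1),\qquad n\ge1 .
\]
For $p$ in some interval $[p_1,\bar p]$ with $p_1<\bar p$, the mass of $\bar k_p-\kappa\ind_{\{1\}}$ is less than $1$. So $K_p$ is strictly positive and belongs to $\mathcal R$. In particular $K_{p_1}\le CK_{\bar p}$. Also, $K_{\bar p}$ is a probability; let $h$ be given by (c) for $K_{\bar p}$. Each $K_p(n)$ is a polynomial in $1/p$ with nonnegative coefficients, hence convex in $1/p$. It follows that there is $p_0\in(p_1,\bar p)$ such that
\begin{equation}\label{Kp}
K_p\le e^hK_{\bar p}\qquad\text{for all }p\in[p_0,\bar p].
\end{equation}

\smallskip\noindent\emph{Step 2: the disorder.}
Let $e_i,e_i'$ be the edges of the path that starts at $(2i,T_{2i})$ and takes the steps $z_2,z_1$. Let $E_i$ be the event that the spine takes the steps $z_1,z_2$ from that point. Put
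\[
H_i:=c\,\ind_{E_i}\,(X_{e_i}-pf(z_2))(X_{e'_i}-pf(z_1)).
\]
Given $T$, the variable $H_i$ is orthogonal to the indicator of any open path that does not use both $e_i$ and $e_i'$. Hence
\[
\tE H_i=0,\qquad\tE[H_iU_{i,i+1}]=c\,f(z_1)^2f(z_2)^2(1-pf(z_1))(1-pf(z_2)).
\]
Choose $c\in(0,1]$ so that the second expression equals $\kappa$. Then $|H_i|\le1$.

Given $T$ and the environment, draw independent signs $\omega_i$ with mean $H_i/2$. Unconditionally they are i.i.d.\ and uniform. Given $\omega$, the time slabs $[2i,2i+2]$ remain independent, with densities $1+\omega_iH_i/2$. On $E_i$, a path using both $e_i$ and $e_i'$ is on the spine at times $2i$ and $2i+2$. Consequently $\tE[U_{i,j}\mid\omega]=\bar k_p(j-i)$ for $j\ge i+2$, while
\[
\tE[U_{i,i+1}\mid\omega]=(\bar k_p(1)-\kappa)+\kappa(1+\omega_i/2).
\]
Insert this in \eqref{dec} and expand. Let $s_1<\dots<s_r$ be the right endpoints of the unit steps at which the second summand is chosen. We obtain
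\[
\sum_m\tE[\bar W_{2m}\mid\omega]=\frac{\sum_nK_p(n)}\kappa\sum_{r\ge0}\ \sum_{0=s_0<\dots<s_r}\ \prod_{j=1}^rK_p(s_j-s_{j-1})\Big(1+\frac{\omega_{s_j-1}}2\Big).
\]
This is a.s.\ finite by \eqref{Kp} and (c). Lemma \ref{ui} concludes the proof.
\end{proof}

\subsection{A nonzero limit forces $p>p_c$}
We use a block argument in the spirit of \cite{BG}. The invariance principle steers the paths, so $f$ needs no symmetry. The method of carrying that principle over to open paths is related to \cite{CY,La2}.

The following is a standard consequence of \cite{LSS}, applied row by row. There is $\eta>0$ with the following property. Consider the lattice with edges $(i,j)\to(i+1,j\pm1)$. Suppose that, given the earlier rows, the states of the sites of row $i$ are $6$-dependent, and each site is good with probability at least $1-2\eta$. Then with positive probability an infinite path of good sites starts at $(0,0)$.

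\begin{proposition}\label{block}
If $\bbP_p(W_\infty>0)>0$, then $p>p_c$.
\end{proposition}

\begin{proof}
\emph{Step 1: the late environment has little influence.}
Let $\sigma:=\inf\{n:W_n>u\}$, with $u\ge1$. Then $\bbP(\sigma<\infty)\le1/u$, and $\bbE\sum_{j<\sigma}I_j<\infty$ by \eqref{jump} and \eqref{stop}. In particular $\max_xW_n(x)\to0$ a.s.

For a set $\cB$ of paths of length $n$ from the origin, let $M_n$ be $p^{-n}$ times the number of open paths in $\cB$, and put $M_j:=\bbE[M_n\mid\cF_j]$. The increment $M_{j+1}-M_j$ is a linear combination of the centered variables $X_e/p$ of that layer. An edge leaving $(j,x)$ has a coefficient in $[0,W_j(x)]$. So the conditional variance is at most $\chi I_j$, and
\[
\bbP(|M_n-M_m|>t)\le\frac1u+\frac\chi{t^2}\,\bbE\sum_{m\le j<\sigma}I_j .
\]
Hence for each $t>0$,
\begin{equation}\label{late}
\lim_{m\to\infty}\ \sup_{n\ge m}\ \sup_{\cB}\ \bbP(|M_n-M_m|>t)=0 .
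\end{equation}

\smallskip\noindent\emph{Step 2: one block.}
Choose $a,\vartheta>0$ with $\bbP(\inf_mW_m\ge a)\ge\vartheta$. Let $\mathrm e$ be the first unit vector. For $y\in\bbR^d$ put $B(y):=\{x\in\bbZ^d:|x-y|_\infty\le\sqrt n\}$. For $x\in B(y)$, let $\cB^\pm_x$ be the set of paths of length $n$ from $x$ such that
\[
|S_j-y-jv|_\infty\le3\sqrt n\quad(j\le n),\qquad S_n\in B(y+nv\pm\sqrt n\,\mathrm e).
\]
Let $M^{x,\pm}$ be the corresponding martingales. By Donsker's theorem there is $c_0>0$ with the following property. For each $m$ and all large $n$, the walk from $x$ belongs to $\cB_x^\pm$ with probability at least $c_0$, whatever its first $m$ steps, uniformly in $y$ and $x\in B(y)$. Thus $M_m^{x,\pm}\ge c_0\,\theta_{0,x}W_m$.

Call $x$ \emph{promising} if $\theta_{0,x}W_m\ge a$. Given an integer $J$, call $x$ \emph{faulty} if
\[
\max_\pm|M^{x,\pm}_n-M^{x,\pm}_m|>\frac{ac_0}2\quad\text{or}\quad\max_z\theta_{0,x}W_n(z)>\frac{ac_0}{2J}.
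\]
We choose $m$, $J$ and $n$ in this order. By \eqref{late}, take $m$ so that the first of these two events has probability at most $\eta\vartheta/8$. The events ``$x$ is promising'' have probability at least $\vartheta$ and a finite range of dependence. By Chebyshev's inequality, take $J$ so that any set of $J$ sites contains at least $\vartheta J/2$ promising ones with probability at least $1-\eta/2$. Finally take $n$ large, so that the second event has probability at most $\eta\vartheta/8$.

Let $A\subset B(y)$ have $J$ elements. By Markov's inequality, fewer than $\vartheta J/2$ of them are faulty with probability at least $1-\eta/2$. So with probability at least $1-\eta$, some $x\in A$ is promising and not faulty. For this $x$ we have $M_n^{x,\pm}\ge ac_0/2$, and each endpoint contributes at most $ac_0/(2J)$. Hence $A$ is joined, by open paths inside the tube, to at least $J$ sites in each of the two target boxes.

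This last event depends on a number of edges that is bounded uniformly in $y$ and $A$. So it has probability at least $1-2\eta$ at some $p'<p$, uniformly in $y$ and $A$.

\smallskip\noindent\emph{Step 3: iteration.}
Work at $p'$ and start from $J$ sites of $B(0)$. Call $(i,j)$ active if at least $J$ sites of $B(inv+j\sqrt n\,\mathrm e)$ are reached at time $in$. Declare an active site good if the event of Step 2 occurs for the first $J$ of these sites. Declare inactive sites good. Tubes with $|j-j'|\ge7$ are disjoint, so the comparison applies. Every site on a good path from $(0,0)$ is active. Thus percolation occurs at $p'$, and $p_c\le p'<p$.
\end{proof}

\subsection{Conclusion}
Clearly (i) implies (ii), and (ii) implies (iii) by Proposition \ref{crit}. Propositions \ref{loc} and \ref{pin} show that (iii) implies (i). Thus $p_c^{(2)}=p_c^{(3)}$. Proposition \ref{pin} also gives the last assertion of the theorem.

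Each $\Phi_N(2/d)$ is continuous and non-increasing in $p$, and $\Phi_1(2/d)=p^{-2/d}$. So the set where (iii) holds is either empty or equal to $[p_c^{(2)},p_{\max})$. In the second case, Proposition \ref{block} applied at $p=p_c^{(2)}$ gives $p_c<p_c^{(2)}$.

In the first case we need only $p_c<p_{\max}$. Take $z_1\ne z_2$ in the support of $f$, with $f(z_1)=\max f$. The sites $(s+t,sz_1+tz_2)$, indexed by $(s,t)$, form an oriented square lattice. Call $(i,j)$ good if all $z_1$-edges in $[im,(i+1)m]\times\{j,j+1\}$ are open and some $z_2$-edge from $(s,j)$ with $im\le s<(i+1)m$ is open. Then $(im,j)$ is joined to both $((i+1)m,j)$ and $((i+1)m,j+1)$. The rows are independent and each is $1$-dependent. The probability of being good exceeds $1-2\eta$ if $m$ is large and then $p$ is close to $p_{\max}$. The same comparison gives $p_c<p_{\max}$. \qed

\section{Proof of Theorem \ref{asym}}

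In this section, limits are taken as $L\to\infty$ for the spread-out model and as $d\to\infty$ for the nearest-neighbor model. We write $p=1+a\gep$ with $a>0$ fixed.

\subsection{Random walk estimates}

\begin{lemma}\label{rw}
In both models $\|f\|_\infty\to0$, $\gep\to0$, and
\begin{equation}\label{H}
b(n)\le C\gep\,n^{-\nu}\qquad(n\ge2).
\end{equation}
In the spread-out model, $\nu=d/2$, $\gep\sim\Sigma_L$ and $\sum_{n\ge1}\|f^{*n}\|_\infty\le C\gep$. In the nearest-neighbor model, $\gep\sim1/(2d^2)$, and any $\nu>1$ is allowed, with $C=C(\nu)$ and $d$ large.
\end{lemma}

\begin{proof}
In the spread-out model, $f\le CL^{-d}$ and $f\ge c\mu$, where $\mu$ is uniform on a cube of side at least $cL$. Coordinatewise one has $\|\mu^{*j}\|_\infty\le CL^{-d}j^{-d/2}$. Write $f$ as a mixture with component $\mu$, and condition on the binomial number of $\mu$-steps among the last $n-1$ steps. This gives $\|f^{*n}\|_\infty\le CL^{-d}n^{-d/2}$. By Cauchy--Schwarz, $\Sigma_L\ge\sum_xf^{*2}(x)^2\ge cL^{-d}$. Finally $b(n)\le f^{*2n}(0)$, and decomposing at the first meeting gives
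\[
0\le\Sigma_L-\gep\le\Big(\sum_{n\ge1}f^{*2n}(0)\Big)^2=O(L^{-2d}).
\]
The claims for this model follow.

In the nearest-neighbor model,
\[
b(2)=f^{*4}(0)-f^{*2}(0)^2=\frac1{2d^2}-\frac3{8d^3}.
\]
Moreover $f^{*2n}(0)=E[\xi_d^{2n}]$, where $\xi_d$ is the average of the cosines of $d$ independent uniform angles. We have $E[\xi_d^{12}]\le Cd^{-6}$. For $d\ge d_0$, Jensen's inequality gives $E[\xi_d^{2j}]\le E[\xi_{d_0}^{2j}]\le C(1+j)^{-d_0/2}$. So for $n\ge3$,
\[
b(n)\le E[\xi_d^{12}]^{1/2}E[\xi_d^{4n-12}]^{1/2}\le Cd^{-3}n^{-d_0/4}.
\]
Take $d_0\ge4\nu$.
\end{proof}

\subsection{Lower bounds}
The next lemma is the bridge count of \cite{La}.

\begin{lemma}\label{bridge}
For every $\zeta>0$ there is $N$ such that eventually $\tP(\bar Z_N\ge2)\ge(1-\zeta)N\gep$.
\end{lemma}

\begin{proof}
By monotonicity we may take $p=1$. A \emph{bridge} is a path of length at least $2$, within the times $[0,N]$, that meets the spine exactly at its two endpoints. By \eqref{H}, the mean number of open bridges is
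\[
\sum_{n=2}^N(N-n+1)b(n)\ge N\gep\Big(1-C\sum_{n\ge2}\min(n/N,1)\,n^{-\nu}\Big).
\]
This is at least $(1-\zeta/2)N\gep$ for a suitable $N$.

Condition on $T$ and on a given bridge $B$ being open. Any other open bridge contains an open path that joins two vertices of $T\cup B$ and uses none of their edges. For each pair of vertices this has probability at most $\|f\|_\infty$. So the probability that there is exactly one open bridge is at least $1-C_N\|f\|_\infty$ times the mean above.
\end{proof}

With $\alpha=2/d$, Lemma \ref{bridge} and \eqref{ident} give
\begin{align*}
\Phi_N(\alpha)&\ge p^{-\alpha N}\big(1+(2^\alpha-1)(1-\zeta)N\gep\big),\\
\sum_y\bbP(Z_N(y)>0)&\le p^N\big(1-\tfrac12(1-\zeta)N\gep\big).
\end{align*}
Note that $p^{\alpha N}=1+(1+o(1))\alpha aN\gep$, uniformly in $\alpha\in(0,1]$.

If $a<(1-\zeta)\lim\psi(2/d)$, the first quantity eventually exceeds $1$, and $p<p_c^{(2)}$ by Theorem \ref{main}. If $a<(1-\zeta)/2$, the second quantity is eventually less than $1$. Its $j$-th power bounds $\bbP(Z_{jN}>0)$, so $p\le p_c$. This proves all the lower bounds.

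\subsection{Upper bounds}
Fix a small $\delta>0$ and put $\ell:=\lfloor\delta/\gep\rfloor$, so that $p^\ell\to e^{a\delta}$. The sequence $\tE\bar Z_n=p^nR_k(n)$ solves the renewal equation with kernel $p^nk(n)$. By induction, for $n\le\ell$,
\begin{equation}\label{one}
R_k(n)\le\tE\bar Z_n\le(1+p^\ell\gep)^\ell\le\exp(\delta e^{a\delta})=1+\delta+O(\delta^2)\le2 .
\end{equation}

Call the intervals $[i\ell,(i+1)\ell]$ \emph{blocks}. Give a pair of paths of length $j\ell$ from the origin the weight $5^{\mathsf m}w(S,S')$, where $\mathsf m$ is the number of blocks in which they meet. Let $\Lambda_j$ be the total weight of the pairs that meet at time $j\ell$ but not at $\ell,\dots,(j-1)\ell$. Let $\Lambda_j'$ be the total weight of those that meet at none of $\ell,\dots,j\ell$.

\begin{lemma}\label{long}
If $\alpha\in(1/\nu,1]$, then $\sum_{j\ge2}\Lambda_j^\alpha\to0$. Moreover, eventually $\sup_j\Lambda_j'<\infty$.
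\end{lemma}

\begin{proof}
For $m\ge1$ put
\[
g(m):=\sum_{0\le s<\ell}\ \sum_{m\ell<t\le(m+1)\ell}b(t-s).
\]
In \eqref{ren}, record the blocks that contain a meeting time, together with the first and last meeting time in each. By \eqref{one}, each such block contributes at most $5\cdot2$. Passing from one of them to the next, $m$ blocks later, contributes at most $g(m)$ after summing over the two meeting times involved. Hence for $j\ge2$ and $j'\ge1$,
\[
\Lambda_j\le\sum_{r\ge1}10^{r+1}g^{*r}(j-1),\qquad\Lambda'_{j'}\le\ell\sum_{r\ge0}10^{r+1}\Big(\sum_mg(m)\Big)^r,
\]
where the factor $\ell$ accounts for the last meeting time. By \eqref{H},
\[
g(1)\le C\gep\sum_{n\le2\ell}n^{1-\nu}\to0,\qquad g(m)\le C\ell^{1-\nu}(m-1)^{-\nu}\quad(m\ge2).
\]
So $\sum_mg(m)^\alpha\to0$. Both claims follow, the first by subadditivity of $x\mapsto x^\alpha$.
\end{proof}

\subsubsection*{The upper bound on $p_c^{(2)}$}
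We use a fractional moment estimate of the type introduced in \cite{DGLT}. Let $\alpha\in(1/\nu,1]$ and $a>\psi(\alpha)$. By concavity, $z^\alpha\le1+(2^\alpha-1)(z-1)$ for all \emph{integers} $z\ge1$. Since $U_{0,1}=\bar W_\ell$, \eqref{one} gives
\[
\limsup\tE U_{0,1}^\alpha\le e^{-\alpha a\delta}\big(1+(2^\alpha-1)\delta+O(\delta^2)\big)<1
\]
for small $\delta$. For $j\ge2$, Jensen's inequality gives $\tE U_{0,j}^\alpha\le\Lambda_j^\alpha$. By Lemma \ref{long}, eventually $\sum_{j\ge1}\tE U_{0,j}^\alpha<1$. Then \eqref{dec} yields
\[
\sum_m\tE\bar W_{m\ell}^\alpha\le\sum_{r\ge0}\Big(\sum_{j\ge1}\tE U_{0,j}^\alpha\Big)^r<\infty .
\]
So $\sum_m\bar W_{m\ell}<\infty$ a.s., and $p\ge p_c^{(3)}$ by Lemma \ref{ui}. It remains to let $\alpha\downarrow2/d$ in the spread-out model and $\alpha\downarrow0$ in the nearest-neighbor model.

\subsubsection*{The upper bound on $p_c$}
Consider the spread-out model, with $a>1/2$. We apply the second moment method to connections across blocks instead of paths. Put $\pi:=f^{*\ell}$. For $y$ in its support, set
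\[
t(y):=\tE[\bar Z_\ell-1\mid T_\ell=y],\qquad r(y):=\tE[1/\bar Z_\ell\mid T_\ell=y].
\]
The induction in \eqref{one} can also be run conditionally on $T$. With Lemma \ref{rw} it gives
\[
\tE[\bar Z_\ell\mid T]\le\Big(1+p^\ell\sum_{n\ge2}\|f^{*n}\|_\infty\Big)^\ell\le1+C\delta .
\]
Thus $t(y)\le C\delta\le1$. Since $1/z\ge1-(z-1)/2$ for integers $z\ge1$, we get $r(y)\ge1-t(y)/2\ge1/2$.

Define
\[
Y_i(x,y):=\frac{\ind\{\text{an open path joins }(i\ell,x)\text{ to }((i+1)\ell,y)\}}{p^\ell\,r(y-x)},
\]
with $Y_i(x,y)=0$ if $\pi(y-x)=0$. By \eqref{ident}, $\bbE Y_i(x,y)=\pi(y-x)$. Hence
\[
V_m:=\sum_{x_0=0,\,x_1,\dots,x_m}\ \prod_{i<m}Y_i(x_i,x_{i+1})
\]
has mean $1$, and $V_m>0$ implies $Z_{m\ell}>0$.

We need two estimates for one block. First, by \eqref{one},
\[
\Lambda_*:=\sum_y\bbE Y_0(0,y)^2=p^{-\ell}\sum_y\frac{\pi(y)}{r(y)}\le p^{-\ell}\Big(1+\frac\delta2+O(\delta^2)\Big),
\]
so $\limsup\Lambda_*<1$ for small $\delta$. Second, two connections either occur disjointly or are realized by open paths that meet. The BK inequality \cite{BK} and $r\ge1/2$ give
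\begin{align*}
\bbE[Y_0(x,y)Y_0(x',y')]&\le\pi(y-x)\pi(y'-x')+4\sum_{S,S'\text{ meet}}w(S,S')\\
&\le\sum_{S,S'}5^{\ind\{S,S'\text{ meet}\}}\,w(S,S'),
\end{align*}
where $S$ runs over the paths from $x$ to $y$, and $S'$ over those from $x'$ to $y'$.

Expand $\bbE V_m^2$ according to the set of indices $i$ with $x_i=x_i'$. A gap of length $1$ between consecutive such indices contributes $\Lambda_*$. A gap of length $j\ge2$ contributes at most $\Lambda_j$. The stretch after the last such index contributes at most $1\vee\sup_j\Lambda_j'$. By Lemma \ref{long} with $\alpha=1$, eventually
\[
\sup_m\bbE V_m^2\le\Big(1\vee\sup_j\Lambda_j'\Big)\sum_{r\ge0}\Big(\Lambda_*+\sum_{j\ge2}\Lambda_j\Big)^r<\infty .
\]
Hence $\bbP(Z_{m\ell}>0)\ge1/\bbE V_m^2$ is bounded away from zero, and $p\ge p_c$. Together with the asymptotics of $\gep$ in Lemma \ref{rw}, this completes the proof of Theorem \ref{asym}. \qed

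\end{document}
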